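\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nrem}[thm]{Remark}
\DeclareMathOperator{\Var}{Var}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}

\begin{document}
\title{Rigidity of invariant measures for random systems of the interval}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For random piecewise linear systems of the interval we prove that every ergodic invariant measure with positive Lyapunov exponent and positive branching entropy is absolutely continuous. We assume only exponential separation, which holds for all algebraic and for almost all expanding systems. For typical expanding systems the invariant densities therefore give all invariant measures and describe the random orbit of every point. As applications, for all $\beta$ below the golden mean outside a set of dimension zero the Bernoulli convolution has local dimension one at every interior point, and in almost every direction every line through the open unit square meets the Sierpi\'nski carpet in dimension exactly $\frac{\log 8}{\log 3}-1$.
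\end{abstract}

\maketitle

\section{Introduction}
A random system of the interval applies at each step a map drawn independently from a given family. Pelikan \cite{Pe} and Morita \cite{Mo} proved that such a system has an absolutely continuous invariant measure if it expands on average. The density was computed for the random $\beta$-transformation of \cite{DK} by Kempton \cite{Ke2} and Suzuki \cite{Su}. Kalle and Maggioni \cite{KM} then treated general piecewise linear systems. They attached a density to each null vector of a finite matrix and showed that, if all maps expand, every invariant density arises in this way. See \cite{DKM} for cases in which their series is finite.

\vskip .2cm
These densities govern the orbit of Lebesgue almost every point, but say nothing about a given point. For a single expanding map no more can be expected, since it has uncountably many singular ergodic measures. It is natural to ask whether these survive when two maps are chosen at random. For random walks on homogeneous spaces and on surfaces there are classification theorems that exclude such measures \cite{BFLM,BQ,BRH}. They concern invertible maps and rely on the presence of several Lyapunov directions, so they do not apply to the interval. Some hypothesis is certainly needed there. For the commuting maps $2x$ and $3x \pmod 1$ the question is Furstenberg's problem, solved by Rudolph \cite{Ru} for measures of positive entropy.

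\vskip .2cm
This article answers the question for piecewise linear systems whose compositions are exponentially separated. We attach to an invariant measure its \emph{branching entropy}, the rate at which the different random orbits of one point generate different affine maps. The main result, Theorem~\ref{t:main}, states that an ergodic invariant measure with positive Lyapunov exponent is absolutely continuous unless its branching entropy vanishes. Individual maps may contract, exact overlaps are allowed, and no assumption is made on the dimension of the measure. In Theorem~\ref{t:all} we deduce that if the system expands on average, has no exact overlaps and offers a choice everywhere, then \emph{all} its invariant measures are absolutely continuous, and so are the limiting distributions of the random orbit of \emph{every} point. This applies to almost every expanding system, and to explicit ones such as the pair $\frac54x$, $\frac54x+\frac12\pmod 1$.

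\vskip .2cm
Control of every orbit gives sharp lower bounds in two classical counting problems. For $1<\beta<2$ let $\cN_n(x)$ be the number of words of length $n$ that begin an expansion $x=\sum_k a_k\beta^{-k}$ with $a_k\in\{0,1\}$. Its average is of order $(2/\beta)^n$, and its relation to the Bernoulli convolution $\nu_\beta$ is studied in \cite{FS,JSS,Ke1}. Shmerkin \cite{Sh2} proved the upper bound $(2/\beta)^{n+o(n)}$ for all $x$ under exponential separation. In the other direction, Feng and Sidorov \cite{FS} obtained some exponential growth at every interior point when $\beta<\frac{1+\sqrt5}2$. The sharp rate at every point is known for typical $\beta$ near 1 from the positivity of the density \cite{JSS}, by convolution arguments that need $\beta<\sqrt2$. We prove in Corollary~\ref{c:bernoulli} that for all $\beta<\frac{1+\sqrt5}{2}$ outside a set of Hausdorff dimension zero,
\[ \lim_{n\to\infty}\cN_n(x)^{1/n}=\frac2\beta\quad\text{and}\quad \lim_{r\to0}\frac{\log\nu_\beta([x-r,x+r])}{\log r}=1\qquad\text{for every }x\in\Big(0,\frac1{\beta-1}\Big).\]
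The golden mean cannot be replaced by a larger number. The second problem concerns slices of the Sierpi\'nski carpet. Marstrand's theorem \cite{Ma} gives the dimension $\frac{\log8}{\log3}-1$ for typical slices, and this is an upper bound for all slices of irrational slope \cite{Sh2}, while for rational slopes typical slices are smaller \cite{MS}. Corollary~\ref{c:carpet} shows that for almost every slope equality holds for every line that meets the open square.

\vskip .2cm
The proof of Theorem~\ref{t:main} is based on the fact that a short piece of an invariant measure is magnified by the dynamics and then placed at a random position. The measure thus contains convolutions of its own pieces, to which we apply Hochman's inverse theorem for entropy \cite{Ho}. The passage from full dimension to absolute continuity follows Ledrappier \cite{Le}, with the intervals of Hofbauer's Markov extension \cite{Hof} as unstable manifolds. The closest earlier result is the theorem of Jordan and Rapaport \cite{JR} on projections of ergodic measures to self-similar sets. If all branches expand and there are no exact overlaps, then full dimension can also be deduced from their theorem and \cite{FH}. Our argument needs neither restriction.

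\vskip .2cm
The paper is organised as follows. Section~\ref{s:prelim} contains the assumptions and the facts on entropy that we use. In Section~\ref{s:scaling} we study an invariant measure at small scales, and in Section~\ref{s:main} we prove Theorem~\ref{t:main}. Section~\ref{s:all} treats individual orbits and Section~\ref{s:examples} gives examples. The last section is devoted to Bernoulli convolutions and slices.

\section{Preliminaries}\label{s:prelim}
Let $\Omega$ be a finite set and $\mathbf p=(p_j)_{j\in\Omega}$ a positive probability vector. Let $I_1,\dots,I_N$ be a partition of $[0,1]$ into intervals of positive length. For $j\in\Omega$ let $T_j:[0,1]\to[0,1]$ be given on $I_i$ by the affine map
\[ f_{i,j}(x)=k_{i,j}x+d_{i,j},\qquad k_{i,j}\ne0.\]
The \emph{random system} $T$ applies $T_j$ with probability $p_j$. A Borel probability measure $\mu$ is \emph{invariant} if $\mu=\sum_jp_j\,\mu\circ T_j^{-1}$, and \emph{ergodic} if it is extremal among the invariant measures. Any compact interval can take the place of $[0,1]$. We write $\lambda$ for Lebesgue measure and take logarithms in base 2.

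\vskip .2cm
Put $E=\{1,\dots,N\}\times\Omega$ and $f_w=f_{w_n}\circ\dots\circ f_{w_1}$ for $w\in E^n$. Different labels may carry the same affine map. The main theorem uses only the first of the following three assumptions.

\vskip .2cm
\noindent{\bf (A1)} There are an integer $L\ge1$ and infinitely many $n$ with the following property. If $w,w'\in E^n$ and $f_w$, $f_{w'}$ are different maps with the same slope, then $|f_w(0)-f_{w'}(0)|\ge2^{-Ln}$.

\vskip .2cm
\noindent This is the exponential separation condition of \cite{Ho}, with exact overlaps permitted.

\vskip .2cm
\noindent{\bf (A2)} For each $i$ we have $\sum_jp_j\log|k_{i,j}|>0$.

\vskip .2cm
\noindent By Jensen's inequality this is weaker than the condition $\sum_jp_j/|k_{i,j}|<1$ of \cite{Pe,KM}.

\vskip .2cm
\noindent{\bf (A3)} There are \emph{no exact overlaps}: if $w,w'\in E^n$ and $f_w=f_{w'}$, then $f_{w_t}=f_{w'_t}$ for all $t$. Moreover, for each $i$ the maps $f_{i,j}$, $j\in\Omega$, are not all equal.

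\vskip .2cm
Since the maps are discontinuous, a limit of orbit distributions is not automatically invariant. We therefore work with a slightly more general object.

\begin{defn}
A \emph{$T$-process} is a stationary process $(X_n,\iota_n,\omega_n)_{n\in\mathbb Z}$ with values in $[0,1]\times\{1,\dots,N\}\times\Omega$ such that, with $e_{n+1}=(\iota_n,\omega_{n+1})$,
\begin{enumerate}
\item[(i)] $X_n\in\overline{I_{\iota_n}}$ and $X_{n+1}=f_{e_{n+1}}(X_n)$;
\item[(ii)] $\omega_{n+1}$ has law $\mathbf p$ and is independent of $(X_k,\iota_k,\omega_k)_{k\le n}$.
\end{enumerate}
\end{defn}

An ergodic invariant measure $\mu$ defines an ergodic $T$-process, namely the stationary Markov chain in which $X_0$ has law $\mu$ and $X_n\in I_{\iota_n}$. Write $e_1^n=e_1\cdots e_n$, and similarly $\omega_1^n$. Let $F_n=f_{e_1^n}$ and let $K_n$ be its slope. The \emph{Lyapunov exponent} and the \emph{branching entropy} of the process, or of $\mu$, are
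\[ \chi=\EE\log|k_{e_1}|\qquad\text{and}\qquad g=\lim_{n\to\infty}\frac1nH(F_n\mid X_0),\]
where $H$ is Shannon entropy. The sequence $H(F_n\mid X_0)$ is subadditive, because $X_n$ is a function of $F_n$ and $X_0$. So the limit exists and $H(F_n\mid X_0)\ge gn$. The slope $K_n$ takes at most $(n+1)^{\#E}$ values, and hence
\begin{equation}\label{q:branch}
H(F_n\mid X_0,K_n)\ge gn-O(\log n).
\end{equation}

For $t\in\mathbb R$ let $\cD_t$ be the partition of $\mathbb R$ into the cells $[k2^{-t},(k+1)2^{-t})$, $k\in\mathbb Z$. For a bounded random variable $Y$ let $\cD_t(Y)$ be the cell containing $Y$, and let $H(Y;t)$ be the entropy of this cell. We use the same notation for the law of $Y$. The following estimates are elementary:
\begin{gather}
|H(aY+b;t)-H(Y;t+\log|a|)|\le1,\qquad |H(Y;t)-H(Y;t')|\le|t-t'|+2,\label{q:scale}\\
H(Y+Y';t)\ge H(Y;t)-1\quad\text{if $Y$ and $Y'$ are independent.}\label{q:conv}
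\end{gather}
We also use Fano's inequality: if $A$ takes at most $M$ values, then $H(A\mid A')\le1+\PP(A\ne A')\log M$.

\vskip .2cm
Let $\mu$ be a probability measure on $[0,1]$ and $i\ge0$ an integer. For $Q\in\cD_i$ with $\mu(Q)>0$, let $\mu_Q$ be the normalised restriction. Call $Q$ \emph{$(\varepsilon,m)$-uniform} for $\mu$ if $H(\mu_Q;i+m)>(1-\varepsilon)m$, and \emph{$(\varepsilon,m)$-atomic} if $H(\mu_Q;i+m)<\varepsilon m$. Let $u_i(\mu)=u_i(\mu;\varepsilon,m)$ be the total mass of the uniform cells of $\cD_i$.

\begin{thm}[{Hochman \cite[Theorem 2.7]{Ho}}]\label{t:hochman}
For every $\varepsilon>0$ and every integer $m\ge1$ there is a $\delta>0$ such that the following holds for all large integers $r$. If $\mu,\eta$ are probability measures on $[0,1]$ with $H(\mu*\eta;r)<H(\mu;r)+\delta r$, then there are disjoint sets $U,A\subseteq\{1,\dots,r\}$ with $\#(U\cup A)>(1-\varepsilon)r$, such that $u_i(\mu)>1-\varepsilon$ for $i\in U$, and the $(\varepsilon,m)$-atomic cells of $\cD_i$ for $\eta$ have $\eta$-mass more than $1-\varepsilon$ for $i\in A$.
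\end{thm}

\begin{lem}\label{l:growth}
Let $\varepsilon<\frac12$, let $m$ and $\delta$ be as in Theorem~\ref{t:hochman}, and let $r$ be large. If
\[ H(\eta;r)>2\sum_{i=1}^ru_i(\mu)+4\varepsilon r,\]
then $H(\mu*\eta;r)\ge H(\mu;r)+\delta r$.
\end{lem}

\begin{proof}
Otherwise we obtain sets $U$ and $A$, and $\#U\le2\sum_iu_i(\mu)$. By telescoping,
\[ H(\eta;r)=\sum_{i=1}^r\frac{H(\eta;i+m)-H(\eta;i)}m+O(m).\]
Each term is at most 1, and it is at most $2\varepsilon$ if $i\in A$. So $H(\eta;r)\le\#U+3\varepsilon r+O(m)$, contrary to the assumption.
\end{proof}

\section{An invariant measure at small scales}\label{s:scaling}
Throughout this section $T$ satisfies (A1), and we fix an ergodic $T$-process with $\chi>0$ and $g>0$. Let $\mu$ be the law of $X_0$ and let $e^-=(e_k)_{k\le0}$ be the past. By the Ergodic Theorem $\frac1n\log|K_n|\to\chi$ almost surely. Put
\[ h=H(\iota_0\mid e^-)\qquad\text{and}\qquad s=\frac h\chi.\]
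By (ii) the process $(e_n)$ has entropy $h+H(\mathbf p)$. Subtracting the entropy of $\omega_1^n$ gives
\begin{equation}\label{q:h}
H(e_1^n\mid\omega_1^n)=nh+o(n)\qquad\text{and}\qquad H(e_1^n\mid\omega_1^n,e^-)=nh.
\end{equation}

\begin{lem}\label{l:positive}
The measure $\mu$ has no atoms, $H(\mu;t)\le st+o(t)$ as $t\to\infty$, and $h>0$.
\end{lem}

\begin{proof}
Let $n$ be as in (A1). Given $X_0$ and $K_n$, the cell $\cD_{Ln}(X_n)$ determines $F_n$. So by \eqref{q:branch},
\begin{equation}\label{q:positive}
H(\mu;Ln)\ge gn-O(\log n)
\end{equation}
for infinitely many $n$. If $\mu$ had an atom at $z$, then by ergodicity it would be carried by the countable set of points $f_w(z)$. This would give $H(\mu;t)=o(t)$, contradicting \eqref{q:positive}.

Fix $0<\varepsilon<\chi$ and let $t=(\chi-\varepsilon)n$. The word $e_1^n$ confines $X_0$ to the interval $F_n^{-1}[0,1]$, which meets at most two cells of $\cD_t$ when $|K_n|\ge2^t$. Since $X_0$ is independent of $\omega_1^n$,
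\[ H(\mu;t)\le H(e_1^n\mid\omega_1^n)+1+(t+1)\PP(|K_n|<2^t)=nh+o(n).\]
Letting $\varepsilon\to0$ gives the upper bound, and then \eqref{q:positive} gives $h>0$.
\end{proof}

In particular, almost surely no $X_n$ is an endpoint of an interval $I_i$. So $X_{n+1}=T_{\omega_{n+1}}(X_n)$, the word $e_1^n$ is the itinerary of $X_0$ under $\omega_1^n$, and $\mu$ is invariant. Define
\begin{align*}
C_n&=\{y\,:\,F_k(y)\in\overline{I_{\iota_k}}\text{ for }0\le k<n\},\\
D_n&=\{y\in[0,1]\,:\,(f_{e_n}\circ\dots\circ f_{e_{k+1}})^{-1}(y)\in\overline{I_{\iota_k}}\text{ for all }k<n\},
\end{align*}
where $F_0$ is the identity. These are closed intervals containing $X_0$ and $X_n$, respectively. We call $C_n$ the \emph{cylinder} of $X_0$. Its interior points have the same itinerary under $\omega_1^n$ as $X_0$. The interval $D_n$ is determined by $(e_k)_{k\le n}$, and
\begin{equation}\label{q:D}
D_n=F_n(D_0\cap C_n)\qquad(n\ge1).
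\end{equation}
Let $\rho_n$ be the distance from $X_n$ to the endpoints of $D_n$. The sequence $(\rho_n)$ is stationary. If $B(x,r)$ denotes the closed ball, then
\begin{equation}\label{q:balls}
B\Big(X_0,\frac{\rho_n}{|K_n|}\Big)\subseteq C_n\subseteq B\Big(X_0,\frac1{|K_n|}\Big).
\end{equation}

\begin{lem}\label{l:dim}
Almost surely $\rho_0>0$. Moreover, $H(\mu;t)=st+o(t)$.
\end{lem}

\begin{proof}
By \eqref{q:D}, $\rho_0=0$ implies $\rho_1=0$, so this event has probability 0 or 1. In the second case $X_0$ is one of two points determined by $e^-$. Then \eqref{q:h} gives $nh\le1$ for all $n$, which contradicts $h>0$.

Now let $t=(\chi+\varepsilon)n$. By \eqref{q:balls}, with probability tending to 1 the cell $\cD_t(X_0)$ lies in the interior of $C_n$, and then $e_1^n$ is the itinerary of its midpoint. Fano's inequality gives $H(e_1^n\mid\omega_1^n,\cD_t(X_0))=o(n)$. Hence $H(\mu;t)\ge nh-o(n)$ by \eqref{q:h}. Let $\varepsilon\to0$ and use Lemma~\ref{l:positive}.
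\end{proof}

The next lemma is the usual characterisation of absolute continuity by entropy, as in \cite{Le}.

\begin{lem}\label{l:ac}
We have $s\le1$. If $s=1$, then $\mu$ is absolutely continuous.
\end{lem}

\begin{proof}
Let $\mu^-$ be the law of $X_0$ given $e^-$, and let $\lambda^-$ be normalised Lebesgue measure on $D_0$. Both are carried by $D_0$. By \eqref{q:D},
\[ -\log\lambda^-(C_n)=\log|K_n|+\log\lambda(D_0)-\log\lambda(D_n).\]
The case $n=1$ shows that $\log\lambda(D_1)-\log\lambda(D_0)$ is bounded above. Its ergodic averages telescope and tend to 0 in probability, so it is integrable with mean 0. Hence $\EE(-\log\lambda^-(C_n))=n\chi$. On the other hand, $\EE(-\log\mu^-(C_n))=nh$ by \eqref{q:h}.

Fix $e^-$ and $\omega_1^n$. The possible cylinders of length $n$ partition $D_0$ up to their endpoints, which almost surely are null for both measures. By Jensen's inequality $h\le\chi$, and equality forces $\mu^-$ and $\lambda^-$ to agree on all cylinders, almost surely. Since $\lambda(C_n)\to0$ almost surely, for each $\varepsilon>0$ the cylinders longer than $\varepsilon$ have total $\mu^-$-mass, and hence total $\lambda^-$-mass, tending to 0. So $\mu^-=\lambda^-$, and $\mu=\EE\lambda^-$ is absolutely continuous.
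\end{proof}

If $s<1$, then the loss of entropy is visible at most places and most scales.

\begin{lem}\label{l:porous}
Suppose that $s<1$ and put $\varepsilon_0=\frac{1-s}8$. For every $\theta>0$ there is an $m$ such that
\[ \limsup_{t\to\infty}\frac1t\sum_{i=0}^tu_i(\mu;\varepsilon_0,m)\le\theta.\]
\end{lem}

\begin{proof}
Let $\sigma=\frac{1+s}2$. Say that $x$ is \emph{good at level $i$} if
\[ \mu(B(x,2^{-i-m}))\ge2^{-\sigma m}\mu(B(x,2^{-i})).\]
Let $Q\in\cD_i$, and let $R\in\cD_{i+m}$ be a subcell of $Q$ that contains a good point and is not the first or last subcell. Then $R$ and its two neighbours have total mass at least $2^{-\sigma m}\mu(Q)$. So the good points of $Q$ lie in at most $3\cdot2^{\sigma m}+2$ subcells. If they carry at least half the mass of $Q$, then
\[ H(\mu_Q;i+m)\le4+\tfrac{1+\sigma}2m\le(1-\varepsilon_0)m\]
for $m$ large. Therefore
\begin{equation}\label{q:ui}
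u_i(\mu;\varepsilon_0,m)\le2\,\PP(X_0\text{ is not good at level }i).
\end{equation}

Choose $0<\zeta<\chi/3$ with $h+3\zeta<\sigma(\chi-3\zeta)$. For an integer $\ell$, let $G_n$ be the event
\[ \mu(C_{n+\ell})\ge2^{-(h+3\zeta)\ell}\mu(C_n),\qquad|K_{n+\ell}|\ge2^{(\chi-\zeta)\ell}|K_n|,\qquad\rho_n\ge2^{-\zeta\ell}.\]
We claim that $q_\ell:=\sup_{n\ge1}\PP(G_n^c)\to0$ as $\ell\to\infty$. For the last two conditions this follows from stationarity. For the first, write $P(\cdot)$ for the probability of the observed word. Since $P(e_1^n)=P(\omega_1^n)\mu(C_n)$, we have
\[ \frac{\mu(C_{n+\ell})}{\mu(C_n)}=\frac{P(e_{n+1}^{n+\ell}\mid e_1^n)}{P(e_{n+1}^{n+\ell})}\cdot\frac{P(e_{n+1}^{n+\ell})}{P(\omega_{n+1}^{n+\ell})}.\]
The reciprocal of the first factor has expectation at most 1, so this factor is less than $2^{-\zeta\ell}$ with probability at most $2^{-\zeta\ell}$. The law of the second factor does not depend on $n$, and by the Shannon--McMillan Theorem it is at least $2^{-(h+2\zeta)\ell}$ with probability tending to 1. This proves the claim.

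Let $\Lambda=\max\{2,\max_e|k_e|\}$ and $m=\lfloor(\chi-3\zeta)\ell\rfloor$, with $\ell$ large. For $i>\zeta\ell+\log\Lambda$, let $n(i)\ge1$ be the first $n$ with $|K_n|\ge2^{i-\zeta\ell}/\Lambda$. Then $|K_{n(i)}|\le2^{i-\zeta\ell}$. If $n=n(i)$ and $G_n$ occurs, then \eqref{q:balls} gives
\[ B(X_0,2^{-i})\subseteq C_n\qquad\text{and}\qquad C_{n+\ell}\subseteq B(X_0,2^{-i-m}),\]
so $X_0$ is good at level $i$. Each $n$ equals $n(i)$ for at most $1+\log\Lambda$ values of $i$. With probability tending to 1 as $t\to\infty$, we have $n(i)\le2t/\chi$ for all $i\le t$. So the expected number of levels $i\le t$ at which $X_0$ is not good is at most $(1+\log\Lambda)\frac{2t}\chi q_\ell+o(t)$. By \eqref{q:ui} it suffices to take $\ell$ large.
\end{proof}

\section{Absolute continuity for the random system $T$}\label{s:main}
We can now prove the main result.

\begin{thm}\label{t:main}
Let $T$ be a random piecewise linear system satisfying (A1). Let $\mu$ be an ergodic invariant measure, or more generally the law of $X_0$ in an ergodic $T$-process. If $\chi>0$ and $g>0$, then $\mu$ is an absolutely continuous invariant measure.
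\end{thm}

The point $X_n=F_n(X_0)$ has law $\mu$. If $F_n$ were independent of $X_0$, then $\mu$ would be a mixture of convolutions. The next lemma shows that this is nearly the case once we condition on a cell slightly shorter than $2^{-\chi n}$. We keep the notation and assumptions of Section~\ref{s:scaling}.

\vskip .2cm
Fix $\kappa>0$, and let $a=\lceil(\chi+\kappa)n\rceil$ and $Q=\cD_a(X_0)$. Let $X_0'$ be a copy of $X_0$ that is conditionally independent of $X_0$ given $Q$, and such that the pair $(X_0,X_0')$ is independent of $\omega_1^n$. Let $F'$ be the affine map given by the itinerary of $X_0'$ under $\omega_1^n$. Write
\[ F'(y)=K'(y+V)\qquad\text{and}\qquad Y=F'(X_0)=K'(X_0+V).\]
Then $(Q,F')$ has the same law as $(Q,F_n)$. Given $(Q,K')$, the variables $X_0$ and $V$ are independent and $X_0$ has law $\mu_Q$. Let $\eta$ be the conditional law of $V$. It is a random measure, depending on $(Q,K')$.

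\begin{lem}\label{l:decouple}
If $t\to\infty$ and $t=O(n)$, then $H(Y;t)\le st+o(n)$.
\end{lem}

\begin{proof}
With probability tending to 1 we have $|K_n|\le2^{(\chi+\kappa/2)n}$ and $\rho_n>2^{-\kappa n/2}$. Then $X_0'$ is an interior point of $C_n$ by \eqref{q:balls}, so $F'=F_n$ and $Y=X_n$. Since $|Y|\le2^{O(n)}$, Fano's inequality gives $H(Y;t)\le H(X_n;t)+o(n)$. Now apply Lemma~\ref{l:dim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Lemma~\ref{l:ac} it is enough to rule out $s<1$. Suppose that $s<1$, and set
\[ \gamma=\frac g{4(L+1)},\qquad\varepsilon=\min\Big\{\varepsilon_0,\frac\gamma4\Big\},\qquad\theta=\frac{\gamma^2}{8(\chi+1)}.\]
Take $m$ from Lemma~\ref{l:porous} for this $\theta$. As $\varepsilon\le\varepsilon_0$, the conclusion of that lemma also holds for $u_i(\mu)=u_i(\mu;\varepsilon,m)$. Take $\delta$ from Lemma~\ref{l:growth} for $\varepsilon$ and $m$, and finally let
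\[ \kappa=\min\Big\{\frac\chi2,\frac12,\frac{\gamma^2}{16},\frac{\gamma\delta}2\Big\}.\]
Let $n\to\infty$ through the integers in (A1), and put
\[ r=(L+1)n,\qquad a_0=\lfloor(\chi-\kappa)n\rfloor,\qquad b=a_0+r.\]
Let $G$ be the event $\big|\log|K'|-\chi n\big|\le\kappa n/2$. It depends only on $K'$, and $\PP(G)\to1$.

\vskip .2cm
We first rescale. Since $K'(X_0'+V)\in[0,1]$ and $X_0'\in Q$, on $G$ the measure $\eta$ is carried by an interval of length at most $2^{-a}+1/|K'|\le2^{-a_0}$. Multiply $\mu_Q$ and $\eta$ by $2^{a_0}$ and translate them to measures $\tilde\mu$ and $\tilde\eta$ on $[0,1]$, using an integer translation for $\mu_Q$. Then the cells of level $i$ for $\tilde\mu$ correspond to the cells of level $a_0+i$ for $\mu_Q$.

\vskip .2cm
Next we show that $\tilde\eta$ often has large entropy. On $G$, by (A1), two different values of $V$ with the same $K'$ differ by at least $2^{-Ln}/|K'|>2^{-b}$. So $H(\eta;b)$ is the full entropy of the conditional law of $F'$. The expectation of this entropy is
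\[ H(F'\mid Q,K')\ge H(F_n\mid X_0,K_n)\ge gn-O(\log n),\]
by \eqref{q:branch}, and the complement of $G$ contributes $o(n)$ to it. Hence $\EE[\mathbf 1_GH(\tilde\eta;r)]\ge4\gamma r-o(n)$. Since $H(\tilde\eta;r)\le r+1$, we get
\begin{equation}\label{q:eta}
\PP\big(G\text{ occurs and }H(\tilde\eta;r)>2\gamma r\big)\ge2\gamma-o(1).
\end{equation}

On the other hand, $\tilde\mu$ usually has few uniform cells. If $a_0+i\ge a$, then $\EE\,u_i(\tilde\mu)=u_{a_0+i}(\mu)$. There are at most $2\kappa n+2$ other levels. As $r\ge2n$ and $b\le(\chi+1)r$, Lemma~\ref{l:porous} gives for large $n$ that
\[ \EE\sum_{i=1}^ru_i(\tilde\mu)\le\kappa r+\theta(\chi+1)r+o(n)\le\frac{\gamma^2r}4.\]
So $\sum_iu_i(\tilde\mu)>\gamma r/2$ has probability at most $\gamma/2$. Together with \eqref{q:eta} and $4\varepsilon\le\gamma$, this shows that with probability at least $\gamma$ the event $G$ occurs and Lemma~\ref{l:growth} applies to $\tilde\mu$ and $\tilde\eta$. In that case
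\[ H(\mu_Q*\eta;b)\ge H(\mu_Q;b)+\delta r-1.\]
By \eqref{q:conv} the same inequality without the term $\delta r$ always holds. By Lemma~\ref{l:dim},
\[ \EE[\mathbf 1_GH(\mu_Q;b)]=H(\mu;b)-H(\mu;a)-o(n)=s(b-a)+o(n).\]

Now let $t=b-\chi n$, so that $b-a=t-\kappa n+O(1)$. On $G$ we have $|t+\log|K'|-b|\le\kappa n/2$. Conditioning on $(Q,K')$ and using \eqref{q:scale}, we obtain
\begin{align*}
H(Y;t)&\ge\EE[\mathbf 1_GH(\mu_Q*\eta;b)]-\kappa n-O(1)\\
&\ge s(b-a)+\gamma\delta r-\kappa n-o(n)\\
&\ge st+2(\gamma\delta-\kappa)n-o(n).
\end{align*}
Since $\kappa\le\gamma\delta/2$, this contradicts Lemma~\ref{l:decouple}.
\end{proof}

\section{All invariant measures and all orbits}\label{s:all}
The aim of this section is to remove the reference to a given measure. For $x\in[0,1]$ and $\omega\in\Omega^{\mathbb N}$ write $T_\omega^kx=T_{\omega_k}\circ\dots\circ T_{\omega_1}(x)$. The sequence $\omega$ is chosen according to the $\mathbf p$-Bernoulli measure, and limits of measures are weak limits.

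\begin{thm}\label{t:all}
Let $T$ satisfy (A1), (A2) and (A3).
\begin{enumerate}
\item[(a)] Every invariant measure of $T$ is absolutely continuous.
\item[(b)] For every $x\in[0,1]$ and almost every $\omega$, every limit point of $\frac1n\sum_{k<n}\delta_{T_\omega^kx}$ is an absolutely continuous invariant measure.
\item[(c)] For any sequence $(x_n)$ in $[0,1]$, the same holds for every limit point of $\frac1n\sum_{k<n}\EE\,\delta_{T_\omega^kx_n}$.
\end{enumerate}
In particular, if $T$ has only one invariant density $\varphi$, then $\varphi\,d\lambda$ is its only invariant measure, and the random orbit of every point is almost surely equidistributed for it.
\end{thm}

\begin{proof}
Let $H_i$ be the entropy of the random affine map $f_{i,\omega_1}$. If there are no exact overlaps, then $F_n$ determines $f_{e_1},\dots,f_{e_n}$. Given the process up to time $k-1$, the map $f_{e_k}$ has entropy $H_{\iota_{k-1}}$. So by the chain rule every $T$-process satisfies
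\begin{equation}\label{q:g}
g\ge\EE H_{\iota_0}.
\end{equation}
Thus $g>0$ by (A3), and $\chi>0$ by (A2). The invariant $\sigma$-algebra of a stationary process is contained, up to null sets, in the $\sigma$-algebra of its past. So almost all ergodic components of a $T$-process satisfy (ii) and are again $T$-processes. By Theorem~\ref{t:main}, in every $T$-process the law of $X_0$ is an absolutely continuous invariant measure. This gives (a).

For (b), consider the sequence $\xi=(T_\omega^kx,\iota_k,\omega_k)_{k\ge1}$, where $T_\omega^kx\in I_{\iota_k}$, and extend it by a fixed value to $k\le0$. Let $S$ be the shift on the compact space $([0,1]\times\{1,\dots,N\}\times\Omega)^{\mathbb Z}$. Every limit point of $\frac1n\sum_{k<n}\delta_{S^k\xi}$ is stationary, and it satisfies (i) because (i) is a closed condition. Let $j\in\Omega$ and let $\phi$ be a continuous function of finitely many coordinates with index at most 0. The variables
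\[ \phi(S^k\xi)\,(\mathbf 1_{\{\omega_{k+1}=j\}}-p_j)\]
are bounded martingale differences, so their averages tend to 0 almost surely. Applying this to a countable dense set of functions $\phi$, we find that almost surely every limit point satisfies (ii). It is then a $T$-process, and (b) follows by compactness. The proof of (c) is the same, using that these variables have expectation 0.
\end{proof}

\begin{nrem}
Suppose that all maps $T_j$ are expanding and that $T$ also meets the hypotheses of \cite[Theorem 5.3]{KM}. That theorem identifies the invariant $L^1(\lambda)$-functions with the null vectors of an explicit finite matrix. By Theorem~\ref{t:all}, the same matrix then describes all invariant measures of $T$ and all limiting distributions of its orbits.
\end{nrem}

\section{Examples}\label{s:examples}
In this section we check the assumptions for several families and show that the hypotheses $g>0$ and $\chi>0$ are needed.

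\subsection{Algebraic and typical systems.}
If all $k_e$ and $d_e$ are algebraic, then (A1) holds. Indeed, $f_w(0)-f_{w'}(0)$ is a signed sum of $2n$ monomials of degree at most $n$ in these numbers, so by Liouville's inequality it is zero or at least $c^n$ in absolute value, for some $c>0$. Hence for every algebraic system, \emph{an ergodic invariant measure with positive Lyapunov exponent is absolutely continuous or has zero branching entropy}. This covers the random tent maps, $W$-shaped maps and $(\alpha,\beta)$-transformations of \cite{KM} with algebraic parameters, including those with contracting branches.

\vskip .2cm
For typical parameters we use a standard estimate, compare \cite{Ho}.

\begin{lem}\label{l:series}
For $n\ge1$ let $\mathcal F_n$ be a set of at most $M^n$ power series $1+\sum_{l\ge1}c_lt^l$ with $|c_l|\le2$. For all $t\in(0,1)$ outside a set of Hausdorff dimension zero there is a $c>0$ such that $|f(t)|\ge c^n$ for all $n$ and all $f\in\mathcal F_n$.
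\end{lem}

\begin{proof}
Fix $t_0<1$. By Jensen's formula the number of zeros of such a series $f$ in $|z|\le\frac{1+t_0}2$ is at most some $m=m(t_0)\ge1$. Dividing by these zeros and applying Harnack's inequality shows that $\{t\in[0,t_0]:|f(t)|<\varepsilon\}$ is covered by $m$ intervals of length $C(t_0)\varepsilon^{1/m}$. So the set of $t\le t_0$ with $\min_{f\in\mathcal F_n}|f(t)|<c^n$ for infinitely many $n$ has dimension at most $m\log M/\log(1/c)$. Let $c\to0$ and discard the countably many zeros.
\end{proof}

\begin{prop}
Let $\#\Omega\ge2$. For Lebesgue almost every choice of the coefficients $(k_e,d_e)_{e\in E}$ with all $|k_e|>1$, and any partition for which they define a random system, (A1), (A2) and (A3) hold.
\end{prop}

\begin{proof}
Only (A1) and (A3) need a proof. With $v_e=1/k_e$ we have $f_w^{-1}(0)=-\sum_id_{w_i}v_{w_1}\cdots v_{w_i}$. Let $w\ne w'$ in $E^n$ first differ at position $r$. Then $f_{w'}^{-1}(0)-f_w^{-1}(0)$ is a linear form in $(d_e)$, in which the coefficient of $d_{w_r}$ is
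\[ v_{w_1}\cdots v_{w_r}\Big(1+\sum_{l\ge1}c_l(v)\Big).\]
Here $c_l$ is a signed sum of at most two monomials of degree $l$. Apply Lemma~\ref{l:series} on each ray $v=tv^0$ with $\max_e|v^0_e|=1$. For almost every $v$ all these coefficients are at least $c^n$ in absolute value, for some $c>0$. By the Borel--Cantelli Lemma, for almost every $(d_e)$ there is a $c_1>0$ with $|f_w^{-1}(0)-f_{w'}^{-1}(0)|\ge c_1^n$ for all $n$ and all $w\neq w'$ in $E^n$. This implies (A1) and (A3).
\end{proof}

\subsection{Two linear maps modulo one.}
Let $T_0(x)=\frac54x\pmod1$ and $T_1(x)=\frac54x+\frac12\pmod1$, with any positive $\mathbf p$. The constants of the branches are $0,-1,\frac12,-\frac12$. An exact overlap would give a non-zero integer polynomial with root $\frac54$ and coefficients at most 3 in absolute value. This is impossible, since its leading coefficient must be divisible by 4. So (A1)--(A3) hold. The map $T_0$ has a unique invariant density, and hence so has $T$ by \cite[Corollary 7]{Pe}. By Theorem~\ref{t:all}, $T$ has exactly one invariant measure and the random orbit of every point is equidistributed for it.

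\subsection{Random $\beta$-transformations.}\label{s:beta}
Call $\beta\in(1,2)$ \emph{separated} if there is a $c>0$ such that $|P(\beta)|\ge c^n$ for all $n$ and all non-zero polynomials $P$ of degree less than $n$ with coefficients in $\{-1,0,1\}$. By Lemma~\ref{l:series} this holds outside a set of Hausdorff dimension zero. It also holds for each algebraic number that is not a root of such a polynomial, for instance each rational number.

\vskip .2cm
The random $\beta$-transformation acts on $[0,\frac1{\beta-1}]$. It applies $\beta x$ to the left of the switch region $[\frac1\beta,\frac1{\beta(\beta-1)}]$, applies $\beta x-1$ to the right of it, and chooses between the two inside it. It has a unique invariant density \cite{DV}, given in \cite{Ke2,Su,KM}. If $\beta$ is separated, then \eqref{q:g} and Theorem~\ref{t:main} show that this density defines the only ergodic invariant measure that gives positive mass to the switch region. For $\beta<\frac{1+\sqrt5}2$ every interior point enters the switch region, so the only other ergodic measures are the point masses at the two endpoints.

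\subsection{Systems with singular invariant measures.}
Take $T_0(x)=2x\pmod1$ and $T_1(x)=2x+\frac12\pmod1$ with equal probabilities. If $\nu$ is $T_0$-invariant, then the average of $\nu$ and its rotation by $\frac12$ is invariant for $T$. This algebraic system has uncountably many singular ergodic measures, although its two maps differ everywhere. Here $F_n$ takes at most two values given $X_0$, so $g=0$. For the pair $2x$, $3x\pmod1$ we also have $g=0$, so Theorem~\ref{t:main} says nothing about Furstenberg's problem. Finally, the maps $\frac x3$ and $\frac{x+2}3$ preserve the Cantor measure, for which $g>0$ and $\chi<0$.

\section{Bernoulli convolutions and slices of the Sierpi\'nski carpet}
Let $\beta>1$, let $\cA$ be a set with $M\ge2$ elements, and let $f_a(x)=\beta x-d_a$ for $a\in\cA$. Put $J=[\frac{\min d_a}{\beta-1},\frac{\max d_a}{\beta-1}]$. An \emph{expansion} of $x$ is a sequence $(a_k)\in\cA^{\mathbb N}$ with $x=\sum_kd_{a_k}\beta^{-k}$. Equivalently, $f_{a_1\cdots a_n}(x)\in J$ for all $n$. Let $\Sigma_x$ be the set of expansions of $x$, with the metric in which cylinders of length $n$ have diameter $\beta^{-n}$. Let
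\[ \cN_n(x)=\#\{w\in\cA^n\,:\,f_w(x)\in J\},\]
and let $\nu$ be the law of $\sum_kd_{a_k}\beta^{-k}$ for independent, uniformly distributed digits. We make three assumptions.

\vskip .2cm
\noindent{\bf (B1)} There is a $c>0$ with $|f_w(0)-f_{w'}(0)|\ge c^n$ for all $n$ and all $w\ne w'$ in $\cA^n$.

\vskip .2cm
\noindent{\bf (B2)} There is a compact interval $J_*\subseteq\operatorname{int}J$ such that for each compact $J_1\subseteq\operatorname{int}J$ and all large $k$, every $x\in J_1$ has at least two words $w\in\cA^k$ with $f_w(x)\in J_*$.

\vskip .2cm
\noindent{\bf (B3)} The measure $\nu$ is absolutely continuous.

\vskip .2cm
\noindent By (B2) every point of $J$ has an expansion, so $\cN_n(x)$ is non-decreasing in $n$. Also $\cN_n$ grows exponentially on $J_*$, while $\int\cN_n\,d\lambda=(M/\beta)^n\lambda(J)$, so $M>\beta$.

\begin{thm}\label{t:count}
Assume (B1)--(B3). Then for every $x\in\operatorname{int}J$,
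\[ \lim_{n\to\infty}\frac{\log\cN_n(x)}n=\log\frac M\beta,\qquad\dim_H\Sigma_x=\frac{\log M}{\log\beta}-1,\qquad\lim_{r\to0}\frac{\log\nu(B(x,r))}{\log r}=1.\]
Both limits are uniform on compact subsets of $\operatorname{int}J$.
\end{thm}

For the upper bounds we use Shmerkin's theorem \cite[Theorem 6.2 and Lemma 1.7]{Sh2}: if (B1) holds and $M\ge\beta$, then for each $\varepsilon>0$ there is a $C$ with
\begin{equation}\label{q:frostman}
\nu(B(x,r))\le Cr^{1-\varepsilon}\qquad\text{for all }x\text{ and }r>0.
\end{equation}
For the lower bounds we build a random system that selects a large share of the expansions of most points, and then apply Theorem~\ref{t:all} to reach all points. Let $R_n(x)=\#\{w\in\cA^n:f_w(x)\in J_*\}$.

\begin{lem}\label{l:most}
For each $\varepsilon>0$ there is a $c_0>0$ such that $\lambda\{x\in J:R_n(x)<c_0(M/\beta)^n\}<\varepsilon$ for all large $n$.
\end{lem}

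\begin{proof}
The operator $S_n\phi=(\beta/M)^n\sum_{w\in\cA^n}\phi\circ f_w$ preserves integrals and fixes the density $\psi$ of $\nu$. So $\{\psi>0\}$ fills at least a fixed proportion of each interval $f_w^{-1}(J)$. Every point of $J$ lies in arbitrarily short intervals of this form. By Lebesgue's Density Theorem, $\psi>0$ almost everywhere on $J$.

Choose $\delta>0$ with $\lambda\{x\in J:\psi(x)<\delta\}<\varepsilon/2$. Choose a compact $J_1\subseteq\operatorname{int}J$ and a constant $C$ such that $A=J_1\cap\{\psi\le C\}$ has $\nu(A^c)<\delta\varepsilon/4$. Then $S_n(\psi\mathbf 1_{A^c})\ge\delta/2$ only on a set of measure less than $\varepsilon/2$. So outside a subset of $J$ of measure less than $\varepsilon$,
\[ C\,S_n\mathbf 1_{J_1}\ge S_n(\psi\mathbf 1_A)\ge\delta/2.\]
By (B2) there is a $k$ such that each word $w$ with $f_w(x)\in J_1$ extends by $k$ letters to a word counted by $R_{n+k}(x)$. The lemma follows.
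\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:count}]
Choose $\delta_0>0$ such that the closed $\delta_0$-neighbourhood $J_0$ of $J_*$ lies in $\operatorname{int}J$. For a large integer $\ell$, divide $J_0$ into intervals $I_i$ with lengths between $\frac12\delta_0\beta^{-\ell}$ and $\delta_0\beta^{-\ell}$. Let $x_i$ maximise $R_\ell$ on $I_i$, and put
\[ W_i=\{w\in\cA^\ell\,:\,f_w(x_i)\in J_*\}.\]
Then $\#W_i\ge2$ by (B2), and $f_w(I_i)\subseteq J_0$ for $w\in W_i$. Let $T$ be the random system on $J_0$ that on $I_i$ applies $f_w$ for a uniformly chosen $w\in W_i$. It has the form of Section~\ref{s:prelim}, with $\mathbf p$ uniform on a set of $\prod_i\#W_i$ elements. It satisfies (A1)--(A3) by (B1).

\vskip .2cm
We claim that the invariant densities of $T$ are bounded independently of $\ell$. Let $P_T$ be the Perron--Frobenius operator, and let $\Var$ denote variation on $\mathbb R$, with functions extended by zero. For an interval $I$ we have $\Var(\phi\mathbf 1_I)\le3\Var_I\phi+\frac2{\lambda(I)}\int_I|\phi|\,d\lambda$. Hence
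\[ \Var(P_T\phi)\le\beta^{-\ell}\sum_i\Var(\phi\mathbf 1_{I_i})\le3\beta^{-\ell}\Var\phi+\frac4{\delta_0}\|\phi\|_1.\]
Let $\beta^\ell\ge6$. Iterating this inequality and approximating in $L^1(\lambda)$ shows that each invariant density has variation, and so supremum, at most $8/\delta_0$.

\vskip .2cm
Define the step function $\Phi=\log\#W_i$ on $I_i$. Then $\Phi\ge1$ and $\Phi\ge\log R_\ell$. Fix $\varepsilon>0$. By Lemma~\ref{l:most} and the bound on the densities, we can choose $\ell$ so large that
\[ \int\Phi\,d\mu\ge\ell\Big(\log\frac M\beta-\varepsilon\Big)=:\Gamma\]
for every absolutely continuous invariant measure $\mu$ of $T$. Such a measure gives no mass to the discontinuities of $\Phi$. So Theorem~\ref{t:all} gives
\begin{align}
\liminf_{n\to\infty}\frac1n\sum_{k<n}\Phi(T_\omega^kx)&\ge\Gamma\quad\text{almost surely, for every }x\in J_0,\label{q:as}\\
\liminf_{n\to\infty}\inf_{x\in J_0}\frac1n\sum_{k<n}\EE\,\Phi(T_\omega^kx)&\ge\Gamma.\label{q:mean}
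\end{align}

For $x\in J_0$ the words chosen by $T$ form a random expansion of $x$. The probability of its observed initial block of length $n\ell$ is $2^{-\sum_{k<n}\Phi(T_\omega^kx)}$. The entropy of this block is at most $\log\cN_{n\ell}(x)$, so \eqref{q:mean} gives
\[ \liminf_{n\to\infty}\inf_{x\in J_0}\frac{\log\cN_n(x)}n\ge\log\frac M\beta-\varepsilon.\]
By \eqref{q:as} and the mass distribution principle, $\dim_H\Sigma_x\ge\Gamma/(\ell\log\beta)$. By (B2) both bounds extend from $J_0$ to any compact subset of $\operatorname{int}J$, and we let $\varepsilon\to0$.

Finally, $\cN_n(x)M^{-n}\le\nu(B(x,\lambda(J)\beta^{-n}))$. Read in one direction, this turns \eqref{q:frostman} into the upper bounds for $\cN_n(x)$ and $\dim_H\Sigma_x$. Read in the other, it gives $\nu(B(x,r))\ge r^{1+o(1)}$, which together with \eqref{q:frostman} proves the last limit.
\end{proof}

\begin{cor}\label{c:bernoulli}
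Let $1<\beta<\frac{1+\sqrt5}2$ be separated, and suppose that the Bernoulli convolution $\nu_\beta$ is absolutely continuous. Then every $x\in(0,\frac1{\beta-1})$ satisfies $\cN_n(x)=(2/\beta)^{n+o(n)}$, and $\nu_\beta$ has local dimension 1 at $x$. The hypotheses hold for all $\beta\in(1,\frac{1+\sqrt5}2)$ outside a set of Hausdorff dimension zero.
\end{cor}

\begin{proof}
Take $f_0(x)=\beta x$ and $f_1(x)=\beta x-1$. Conditions (B1) and (B3) are assumed. Let $y_0=\frac1{\beta^2-1}$ and $y_1=\frac\beta{\beta^2-1}$, so that $f_0(y_0)=y_1$ and $f_1(y_1)=y_0$. Since $\beta^2<\beta+1$, the interval $J_*=[f_1(y_0),f_0(y_1)]$ lies in $\operatorname{int}J$. Both maps send $[y_0,y_1]$ into $J_*$. An interior point to the left of $y_0$ increases under $f_0$ until it enters $[y_0,y_1]$, and one to the right of $y_1$ decreases under $f_1$ until it does so. The time needed is bounded on compact sets, and points of $J_*$ stay in $J_*$ meanwhile. This proves (B2). The last statement follows from Section~\ref{s:beta} and Shmerkin's theorem \cite{Sh1} that $\nu_\beta$ is absolutely continuous outside a set of dimension zero.
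\end{proof}

An explicit example is the real root $\beta\approx1.521$ of $x^3=x+2$. It is separated because it is not a unit, and $\nu_\beta$ is absolutely continuous by \cite{Ga}. For $\beta>\frac{1+\sqrt5}2$ the point $y_0$ has only one expansion, so the corollary fails.

\begin{cor}\label{c:carpet}
For Lebesgue almost every slope, every line of that slope that meets the open unit square intersects the Sierpi\'nski carpet in a set of Hausdorff dimension $\frac{\log8}{\log3}-1$.
\end{cor}

\begin{proof}
By symmetry it is enough to consider the lines $x+uy=t$ with $0<u<1$. Take $\beta=3$, $\cA=\{0,1,2\}^2\setminus\{(1,1)\}$ and $d_{(i,j)}=i+uj$. Then $J=[0,1+u]$, and the line meets the open square exactly when $t\in\operatorname{int}J$. The slice is the image of $\Sigma_t$ under the coding map of the carpet. This map preserves Hausdorff dimension, because a ball of radius $3^{-n}$ meets a bounded number of squares of level $n$.

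The measure $\nu$ is a projection of the natural measure on the carpet, which has finite 1-energy. So (B3) holds for almost every $u$ by Marstrand's projection theorem, see \cite[Theorem 9.7]{Mat}. For different words of length $n$ we have $f_w(0)-f_{w'}(0)=a+ub$, with integers $(a,b)\ne(0,0)$ and $|b|<3^n$. So (B1) holds when $u$ is neither rational nor a Liouville number.

For (B2) let $J_*=[\frac u2,1+\frac u2]$. We check that $3J_*=[\frac{3u}2,3+\frac{3u}2]$ is covered twice by the intervals $d_a+J_*$. The digits with $j=0$ cover $[\frac u2,3+\frac u2]$, and those with $j=2$ cover $[\frac{5u}2,3+\frac{5u}2]$. The digit $(0,1)$ covers $[\frac{3u}2,\frac{5u}2]$, and the digit $(2,1)$ covers $[3+\frac u2,3+\frac{3u}2]$. So each point of $J_*$ has two digits that map it into $J_*$. Any other interior point enters $J_*$ under iteration of $f_{(0,0)}$ or $f_{(2,2)}$, in a time that is bounded on compact sets. Now apply Theorem~\ref{t:count}.
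\end{proof}

\begin{nrem}
Our arguments give no rate of convergence in Theorem~\ref{t:all}. We do not know whether Theorem~\ref{t:main} holds without (A1), or whether Theorem~\ref{t:count} holds without (B3).
\end{nrem}

\end{document}
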